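\documentclass{article}
\usepackage[a4paper,margin=2.2cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,bm,enumitem}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{definition}[theorem]{Definition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\setlist[enumerate]{label=(\alph*)}
\newcommand{\bd}{\bm{d}}
\newcommand{\Gnd}{\mathcal{G}(\bd)}
\newcommand{\Gnp}{\mathcal{G}(n,p)}
\newcommand{\ch}{\operatorname{ch}}
\newcommand{\prob}{\mathbb{P}}
\newcommand{\expec}{\mathbb{E}}
\newcommand{\eps}{\varepsilon}
\newcommand{\pl}{\lambda^{O(1)}}

\title{Colouring large induced subgraphs of random graphs\\ with given degree sequences}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We study colourings of a uniformly random graph $G$ with degree sequence $\bd$ and of its induced subgraphs. For a wide class of sequences, we determine the chromatic number and the choice number asymptotically and show that they agree. If the maximum degree is $o(\sqrt M)$, where $M$ is the degree sum, then both are asymptotic to $D/(2\ln D)$ whenever $D\to\infty$, where $D$ is the maximum of $d(U)^2/(|U|M)$ over vertex sets $U$. A variational formula extends this to sequences with much larger degrees, including power laws with exponent between $2$ and $3$. Our estimate holds for all induced subgraphs simultaneously, and we also treat site percolation. As a special case, the choice number of $\Gnp$ is asymptotic to its chromatic number whenever $np\to\infty$ and $p\to0$. Earlier proofs of this required $p\ge n^{-1/3+\eps}$.
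\end{abstract}

\section{Introduction}

Let $\bd=(d(1),\dots,d(n))$ be a graphical sequence, and let $\Gnd$ be a graph chosen uniformly from the simple graphs with these degrees. This model includes random regular graphs, the usual null models for scale-free networks and, after conditioning on its degrees, the binomial random graph $\Gnp$. Southwell and Wormald \cite{SW} described the degree sequence of the subgraph $G[S]$ of $G\in\Gnd$ induced by a fixed or random set $S$. They used it to locate the giant component threshold, and named the chromatic number as a further application. Their method transfers known results about $\Gnd$ to $G[S]$. For colouring there is little to transfer when the degrees are irregular, since the known results give only the order of magnitude, and only for restricted sequences.

In this paper we find the asymptotic value of the chromatic number $\chi$ of $\Gnd$ and of its large induced subgraphs. We show that the \emph{choice number} $\ch$ has the same value. This is the least $k$ such that, whenever each vertex is given a list of $k$ colours, there is a proper colouring from the lists. The main result is Theorem~\ref{thm:main}. It says that with probability tending to $1$ (a.a.s.) a single formula describes $\chi(G[S])$ and $\ch(G[S])$ for all $S$ at once. In particular, $S$ may be chosen after $G$ is seen.

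The chromatic number of $\Gnp$ was determined asymptotically by Bollob\'as \cite{Bol} and {\L}uczak \cite{Luc}, and that of random regular graphs in \cite{FL,CFRR,KSVW01}. For other degree sequences, Frieze, Krivelevich and Smyth \cite{FKS} gave conditions under which $\chi=\Theta(\bar d/\ln\bar d)$, where $\bar d$ is the average degree. Gao and Ohapkin \cite{GO} relaxed these conditions. For block models with independent edges, asymptotic formulae were found by Martinsson, Panagiotou, Su and Truji\'c \cite{MPST} and by Isaev and Kang \cite{IK}, who also treated a Chung--Lu model. The variational quantity that we use is adapted from these two papers.

The choice number has been harder to determine, even for $\Gnp$. Kahn proved that it is asymptotic to the chromatic number for constant $p$ (see \cite{Alon}). Krivelevich \cite{Kri} extended this down to $p=n^{-1/4+\eps}$, and Krivelevich, Sudakov, Vu and Wormald \cite{KSVW03} reached $p=n^{-1/3+\eps}$. For smaller $p$, the order of magnitude was found in \cite{AKS,Vu}, and Krivelevich and Vu \cite{KV} showed that $\ch\le(2+o(1))\chi$. To our knowledge, removing this factor of $2$ has remained open; see the survey \cite{KM}. Corollary~\ref{cor:gnp} removes it for all $p\to0$ with $np\to\infty$, and does the same for random regular graphs.

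Kahn's argument needs an almost maximum independent set inside \emph{every} large vertex set. In a sparse graph, the usual concentration bounds are too weak for the union bound that this requires. We first combine the second moment method with concentration, as in \cite{Fri,Luc}, to colour almost all of a smaller set. We then amplify the probability by applying Finner's inequality \cite{Fin} to many overlapping smaller sets. Switchings transfer the result to $\Gnd$. A separate deterministic argument combines colourings of vertices whose degrees have different orders of magnitude. We do not treat dense graphs, or sequences whose chromatic number stays bounded.

\section{Main results}\label{sec:results}

We assume that $d(1)\ge\dots\ge d(n)$ and write $\Delta=d(1)$. For $A\subseteq[n]$, let $d(A)=\sum_{v\in A}d(v)$, and let $M=d([n])$. Following \cite{GO}, let $J=d(1)+\dots+d(\Delta)$. Thus $J\le\Delta^2$, and $J$ bounds the total degree of any neighbourhood. We write $e(A)$ for the number of edges of $G$ inside $A$. Asymptotics refer to $n\to\infty$.

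\subsection{Subgraphs induced on a vertex set}

\begin{definition}\label{def:phi}
For $u,v\in[n]$, possibly equal, let $W(u,v)=\ln(1+d(u)d(v)/M)$. For a non-negative vector $y$ indexed by vertices, let $|y|$ be the sum of its entries, and define
\[
w(y)=\sup_{0\le z\le y,\ z\ne0}\frac{z^{T}Wz}{|z|},\qquad
\Phi(y)=\inf\Big\{\sum_i w(y^i):\ \sum_i y^i=y\Big\}.
\]
Here $w(0)=0$, and the infimum is over finite families of non-negative vectors. We identify sets with their indicator vectors and write $W(A,B)=\sum_{u\in A,\,v\in B}W(u,v)$. Finally, let
\[
\Phi_0(S)=\max_{\emptyset\ne U\subseteq S}\frac{d(U)^2}{|U|M},\qquad \Phi_0(\emptyset)=0.
\]
\end{definition}

The probability that $u$ and $v$ are non-adjacent is about $e^{-W(u,v)}$. Thus $w(I)$ measures how hard it is for $I$ to be independent, and $\Phi(S)$ is the cost of the best fractional partition of $S$ into such sets. The simpler quantity $\Phi_0(S)$ is the largest average degree that the rule $\prob(uv\in E(G))\approx d(u)d(v)/M$ predicts for a subset of $S$. Its maximum is attained by an initial segment of $S$.

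\begin{proposition}\label{prop:basic}
The following hold.
\begin{enumerate}
\item The functions $w$ and $\Phi$ are monotone and positively homogeneous, and $\Phi$ is subadditive. For a non-empty set $I$, we have $w(I)=\max_{\emptyset\ne A\subseteq I}W(A,A)/|A|$.
\item For non-empty $S$, we have $|S|\min_{u,v\in S}W(u,v)\le\Phi(S)\le\Phi_0(S)\le\max_{v\in S}d(v)$.
\item If $\Delta^2=o(M)$, then $\Phi(S)=(1+o(1))\Phi_0(S)$ uniformly in $S$.
\end{enumerate}
\end{proposition}
\begin{proof}
The first sentence of (a) is immediate. For the second, the function $z^TWz-c|z|$ is convex in each coordinate, so its maximum over a box is attained at a corner. The lower bound in (b) follows by taking $z=y$ in the definition of $w$. The upper bounds follow from $W(u,v)\le d(u)d(v)/M$ and $d(U)\le M$. In (c), we have $W(u,v)\sim d(u)d(v)/M$. For the matrix with entries $d(u)d(v)/M$, the Cauchy--Schwarz inequality shows that $w$ is subadditive, so $\Phi$, $w$ and $\Phi_0$ agree on sets.
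\end{proof}

\begin{theorem}\label{thm:main}
Let $\bd$ be a graphical sequence with $J=o(M)$, and let $K\ge0$ be constant. Let $V\subseteq[n]$ be such that $D=\Phi(V)\to\infty$ and
\begin{equation}\label{eq:cap}
d(v)\le\sqrt M\,(\ln D)^K\quad\text{for all }v\in V.
\end{equation}
Then for every constant $\eps>0$, a.a.s.\ $G\in\Gnd$ satisfies
\[
\frac{\Phi(S)-\eps D}{2\ln D}\le\chi(G[S])\le\ch(G[S])\le\frac{\Phi(S)+\eps D}{2\ln D}\qquad\text{for every }S\subseteq V.
\]
\end{theorem}

The set $V$ may be arbitrarily small compared with $[n]$, and $D$ may grow arbitrarily slowly. Some condition like \eqref{eq:cap} is needed, since a single vertex of very large degree has large $\Phi$. However, adding a vertex raises $\chi$ and $\ch$ by at most $1$, so $o(D/\ln D)$ vertices of any degree may be added to $V$ without affecting the asymptotics. By Proposition~\ref{prop:basic}(c), we obtain the following explicit form.

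\begin{corollary}\label{cor:explicit}
Suppose that $\Delta^2=o(M)$. Let $V\subseteq[n]$ be such that $D=\Phi_0(V)\to\infty$. Then a.a.s.\ $\chi(G[S])$ and $\ch(G[S])$ both equal $(\Phi_0(S)+o(D))/(2\ln D)$, uniformly over all $S\subseteq V$. In particular, if
\[
D=\max_{1\le j\le n}\frac{(d(1)+\dots+d(j))^2}{jM}\to\infty,
\]
then a.a.s.\ $\chi(G)\sim\ch(G)\sim D/(2\ln D)$.
\end{corollary}

We prove Theorem~\ref{thm:main} in Section~\ref{sec:colour}, using the results of Sections~\ref{sec:edges} and~\ref{sec:indep}.

\subsection{Random induced subgraphs and other models}

Let $G_{\bd}(p)$ be the site-percolated graph, in which each vertex of $\Gnd$ is kept independently with probability $p$.

\begin{corollary}\label{cor:perc}
Suppose that $\Delta^2=o(M)$. Let $D=\Phi_0([n])$, and suppose that $pD\to\infty$. Then a.a.s.
\[
\chi(G_{\bd}(p))\sim\ch(G_{\bd}(p))\sim\frac{pD}{2\ln(pD)}.
\]
\end{corollary}

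\begin{corollary}\label{cor:gnp}
Let $d\to\infty$ with $d=o(n)$. Let $G$ be either $\mathcal G(n,d/n)$ or a random $d$-regular graph on $n$ vertices. Then a.a.s.\ $\chi(G[S])$ and $\ch(G[S])$ both equal $(|S|/n+o(1))\,d/(2\ln d)$, uniformly over all $S\subseteq[n]$. In particular, a.a.s.\ $\ch(G)\sim\chi(G)$.
\end{corollary}

In the last application, the average degree is bounded and $\Delta$ may be much larger than $\sqrt M$.

\begin{corollary}\label{cor:power}
Let $2<\tau<3$ and $c,\mu>0$ be constants, and suppose that $M\sim\mu n$. Suppose that the number of vertices of degree at least $j$ is $O(nj^{1-\tau})$ uniformly in $j\ge1$, and is $(c+o(1))nj^{1-\tau}$ when $j=\Theta(\sqrt n)$. Then there is a constant $\kappa=\kappa(\tau,c,\mu)>0$ such that a.a.s.
\[
\chi(G)\sim\ch(G)\sim\kappa\,n^{(3-\tau)/2}/\ln n.
\]
\end{corollary}

These three corollaries are proved in Section~\ref{sec:appl}.

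\section{Distribution of edges in induced subgraphs}\label{sec:edges}

\subsection{Switchings}

Estimates of the following kind go back to McKay \cite{McK}; see also \cite{GO}. The switching of three edges in (c) is of the type introduced by McKay and Wormald \cite{MW}.

\begin{lemma}\label{lem:switch}
Let $u$ and $v$ be distinct vertices of a set $A$. For an event $\mathcal E$, let $N_1$ and $N_0$ count the graphs in $\mathcal E$ with and without the edge $uv$ respectively.
\begin{enumerate}
\item If $\mathcal E$ is determined by the pairs inside $A$ other than $uv$, then $N_1(M-4J-2d(A))\le N_0\,d(u)d(v)$.
\item If $\mathcal E$ is the event $H\subseteq G$, where $uv\notin E(H)$, then $N_1(M-4J-2|E(H)|)\le N_0\,d(u)d(v)$.
\item If $\mathcal E$ says that certain pairs inside $A$, other than $uv$, are non-edges, then $N_1M^2\ge N_0\,d(u)d(v)(M-4J-2d(A))$.
\end{enumerate}
\end{lemma}
\begin{proof}
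Every closed neighbourhood $N[\cdot]$ has total degree at most $2J$. Given a graph in $\mathcal E$ containing $uv$, choose an ordered edge $(y,z)$ with $y\notin N[u]$ and $z\notin N[v]$. In (a) we also require $y,z\notin A$, and in (b) that $yz\notin E(H)$. Replace $uv,yz$ by $uy,vz$. The result is a simple graph in $\mathcal E$ without $uv$. The number of choices is at least the stated factor of $N_1$, and each graph is created in at most $d(u)d(v)$ ways. This proves (a) and (b).

For (c), take a graph in $\mathcal E$ without $uv$. Choose neighbours $y$ of $u$ and $z$ of $v$, possibly equal. Then choose an ordered edge $(y',z')$ with $y',z'\notin A$, $y'\notin N[y]$ and $z'\notin N[z]$. Replace $uy,vz,y'z'$ by $uv,yy',zz'$. The result is simple and lies in $\mathcal E$. There are at least $d(u)d(v)(M-4J-2d(A))$ choices. The switching is determined by its result and the ordered edges $(y,y')$ and $(z,z')$, so each graph is created in at most $M^2$ ways.
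\end{proof}

\subsection{Weights, cells and zones}

Until the end of Section~\ref{sec:colour}, we assume the hypotheses of Theorem~\ref{thm:main}, fix $0<\eps<1/100$, and take $n$ sufficiently large. It suffices to prove the theorem with $\eps D$ replaced by an absolute constant times $\eps D$. Other implicit constants may depend on $\eps$ and $K$. Define
\[
\lambda=\ln D,\qquad T=\lceil D/\lambda^2\rceil,\qquad \beta=\lambda^{2K+3},\qquad q=\lceil1/\eps\rceil,\qquad\delta=\eps/30.
\]

We make two reductions, keeping the number $D$ fixed. First, we delete from $V$ all vertices of degree less than $T$. By Proposition~\ref{prop:basic}, this changes each $\Phi(S)$ by at most $T$. These vertices can be coloured last, since our lists will have more than $T$ colours.

Second, let the \emph{weight} $x_v$ of $v\in V$ be the least integer power of $1+\eps$ that is at least $(1+\eps)d(v)/\sqrt M$, and redefine $W(u,v)=\ln(1+x_ux_v)$. This multiplies $W$, $w$ and $\Phi$ by factors between $1$ and $(1+\eps)^4$. Now $\Phi(V)\le2D$, $x_v\le2\lambda^K$ and $W(u,v)=O(\ln\lambda)$. We write $x(Y)=\sum_{v\in Y}x_v$.

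A \emph{cell} is the set of all vertices of $V$ having a given weight. The values $w(y)$ and $\Phi(y)$ depend only on the totals of $y$ over the cells, which we call its \emph{profile}. We apply $w$ and $\Phi$ directly to profiles.

Let $\Gamma$ be the random graph on $V$ with independent edges and $\prob(uv\notin E(\Gamma))=e^{-W(u,v)}$.

\begin{corollary}\label{cor:dom}
Let $A\subseteq V$ with $d(A)=o(M)$, and let $H$ be a graph on $V$ with at most $M/5$ edges. Then
\begin{enumerate}
\item $G[A]$ and $\Gamma[A]$ can be coupled so that $G[A]\subseteq\Gamma[A]$;
\item $\prob(A\text{ is independent in }G)\le\exp\big(-(1-5\eps)\sum_{\{u,v\}\subseteq A}W(u,v)\big)$, the sum being over pairs of distinct vertices;
\item $\prob(H\subseteq G)\le\prod_{uv\in E(H)}2x_ux_v$.
\end{enumerate}
\end{corollary}
\begin{proof}
Reveal the relevant pairs one at a time and apply Lemma~\ref{lem:switch}. The conditional odds of the edge $uv$ are at most $x_ux_v$ in (a), at least $(1-5\eps)x_ux_v$ in (b), and at most $2x_ux_v$ in (c). In (b), use the inequality $\ln(1+cz)\ge c\ln(1+z)$ for $0\le c\le1$.
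\end{proof}

For $Y\subseteq V$, define
\[
\|Y\|=\sup_{z>0}\ z^2\,|\{v\in Y:x_v\ge z\}|.
\]
This is monotone and subadditive. Proposition~\ref{prop:basic}(b) and the inequality $\ln(1+z^2)\ge z^2/(1+z^2)$ give $\|V\|\le10\lambda^{2K}D$. The $i$th largest weight in $Y$ is at most $\sqrt{\|Y\|/i}$, and $|Y|\le M/T$. Hence, for non-empty $Y$ and $z>0$,
\begin{equation}\label{eq:thin}
x(Y)^2\le4\|Y\||Y|,\qquad \Big(\frac{d(Y)}M\Big)^2\le\frac{x(Y)^2}{T|Y|}\le\frac{4\|Y\|}T,\qquad\sum_{v\in V}\min\{1,(zx_v)^3\}\le3z^2\|V\|.
\end{equation}

For an integer $s$, define the \emph{zone} $Z_s=\{v\in V:\beta^{-s}<x_v\le\beta^{1-s}\}$, and let $U_s=\bigcup_{i\le s}Z_i$. Zones with $s<0$ are empty, and $|U_s|\le\|V\|\beta^{2s}$. Summing a geometric series shows that
\begin{equation}\label{eq:zones}
\text{if }|Y\cap Z_s|\le c\beta^{2s}\text{ for all }s,\text{ then }\|Y\|\le2c\beta^2.
\end{equation}

\subsection{Edges within thin sets and between distant zones}

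\begin{lemma}\label{lem:sparse}
Let $0<\alpha<1$ be constant. Then a.a.s.\ every $Y\subseteq V$ with $\|Y\|\le D^\alpha$ satisfies $e(Y)\le400D^\alpha|Y|$.
\end{lemma}
\begin{proof}
Let $Y$ be a minimal counterexample, with $j$ vertices and $m>400D^\alpha j$ edges. Then $G[Y]$ has minimum degree at least $3$. By \eqref{eq:thin}, $x(Y)^2\le m/100$ and $m\le d(Y)=o(M)$.

Fix $Y$ and $m$ satisfying these inequalities. At most $(2m-1)!!/\prod_vk_v!\le m^m/\prod_v k_v!$ graphs on $Y$ have given degrees $(k_v)$ with sum $2m$. Put $z=4\sqrt m$. By Corollary~\ref{cor:dom}(c), the probability that $G[Y]$ has $m$ edges and minimum degree at least $3$ is at most
\[
\frac{(2m)^m}{z^{2m}}\prod_{v\in Y}\sum_{i\ge3}\frac{(zx_v)^i}{i!}\le8^{-m}e^{zx(Y)}\prod_{v\in Y}\min\{1,(zx_v)^3\}\le5^{-m}\prod_{v\in Y}\min\{1,(zx_v)^3\}.
\]
By \eqref{eq:thin}, the last product summed over all $Y$ of size $j$ is at most $(48e\|V\|m/j)^j$. This is at most $2^m$, because $m/j\ge D^\alpha$. Summing over $j\le m$ and $m\ge D^\alpha$ gives $o(1)$.
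\end{proof}

Let $B_s$ be the set of vertices in $V\setminus U_{s+1}$ with at least $T$ neighbours in $U_s$. It is empty for $s<0$.

\begin{lemma}\label{lem:far}
A.a.s.\ $|B_s|\le\beta^{2s}$, and hence $\|B_s\|\le1$, for every $s$.
\end{lemma}
\begin{proof}
Let $s\ge0$ and $b=\lceil\beta^{2s}\rceil$. We may assume that $V\setminus U_{s+1}$ contains a vertex $v$. Then $T/\sqrt M\le x_v\le\beta^{-s-1}$, so $bT\le M/5$. If $|B_s|\ge b$, then $G$ contains $b$ stars with distinct centres outside $U_{s+1}$, each having $T$ leaves in $U_s$. By Corollary~\ref{cor:dom}(c), this has probability at most $\nu^b/b!$, where
\[
\nu=\sum_{v\in V\setminus U_{s+1}}\frac{(2x_vx(U_s))^T}{T!}.
\]
We have $x(U_s)\le2\|V\|\beta^s$ and $\|V\|=o(\beta T)$. So each summand is at most $2^{-T}(\beta^{s+1}x_v)^3$, and \eqref{eq:thin} gives $\nu\le b/(eD)$. The probability is therefore at most $D^{-b}$. The sum of these bounds over $s$ is $o(1)$.
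\end{proof}

\section{Independent sets in induced subgraphs}\label{sec:indep}

\subsection{An upper bound}

\begin{lemma}\label{lem:upper}
A.a.s.\ every independent set $I\subseteq V$ satisfies $w(I)\le2(1+10\eps)\lambda$.
\end{lemma}
\begin{proof}
By Proposition~\ref{prop:basic}(a), it suffices to show that a.a.s.\ no minimal set $A$ with $W(A,A)>2(1+10\eps)\lambda|A|$ is independent. Let $A$ be such a set, of size $j$. Comparing $A$ with $A\setminus\{v\}$ gives
\[
x_vx(A)\ge W(\{v\},A)\ge\lambda\quad\text{for all }v\in A,\qquad W(A,A)\le3\lambda j.
\]
Hence $x(A)^2\le(1+4\lambda^{2K})W(A,A)\le\pl j$, and $d(A)=o(M)$ by \eqref{eq:thin}. Also, every $v\in A$ has $x_v^2\ge1/(\pl j)$. At most $\pl Dj$ vertices have this property, so there are at most $D^{(1+o(1))j}$ such sets $A$ of size $j$.

The sum of $W$ over pairs of distinct vertices of $A$ is at least $(1+9\eps)\lambda j$. By Corollary~\ref{cor:dom}(b), $A$ is independent with probability at most $D^{-(1+3\eps)j}$. The union bound completes the proof.
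\end{proof}

\subsection{Independent sets in every large set}

Define the \emph{window} $V_t=Z_t\cup\dots\cup Z_{t+q-1}$. Each window contains at most $h=O(\ln\lambda)$ cells. For $t\ge0$, put
\[
\omega=\omega_t=\ln(1+\beta^{2-2t}),\qquad a=a_t=\lceil\sqrt\lambda/\omega\rceil.
\]
The ratios $a/\beta^{2t}$ and $\beta^{2t}/a$ are at most $\pl$. Uniformly in $t\ge0$, for $u,v\in V_t$ and $Y\subseteq V_t$, we therefore have
\begin{equation}\label{eq:window}
\begin{gathered}
a\ge\lambda^{1/3},\qquad a\omega\le2\sqrt\lambda,\qquad \omega/\pl\le W(u,v)\le\omega,\\
|V_t|\le\pl Da,\qquad\|Y\|\le\pl|Y|/a.
\end{gathered}
\end{equation}

A family of integers $m=(m_C)_{C\in\mathcal C}$, where $\mathcal C$ is a non-empty set of cells of $V_t$, is \emph{admissible} if $m_C\ge a$ for all $C\in\mathcal C$ and $w(m)\le2(1-\eps)\lambda$. By \eqref{eq:window}, an admissible family satisfies
\begin{equation}\label{eq:msize}
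|m|\le\pl a,\qquad \omega|m|\le\pl.
\end{equation}
A vertex set \emph{realises} $m$ if it is independent and has at least $(1-\eps)m_C$ vertices in each $C\in\mathcal C$.

We use McDiarmid's inequality \cite{McD}. Suppose that $f$ is a function of independent variables, and that changing the $i$th variable changes $f$ by at most $c_i$. Then each of $\prob(f\ge\expec f+z)$ and $\prob(f\le\expec f-z)$ is at most $\exp(-2z^2/\sum_ic_i^2)$.

\begin{lemma}\label{lem:second}
Let $m$ be admissible and let $r=\lfloor D^{1-6\delta}\rfloor$. Let $Y$ consist of $rm_C$ vertices from each $C\in\mathcal C$. The probability that no subset of $Y$ realises $m$ in $\Gamma$ is at most $\exp(-\eps^2ra/(2h))$.
\end{lemma}
\begin{proof}
Call a map $\sigma:Y\to[r]$ \emph{balanced} if each colour is used exactly $m_C$ times in each $C\in\mathcal C$. Let $X$ count the balanced maps that are proper colourings of $\Gamma[Y]$. We first bound $\prob(X>0)$ from below.

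All balanced maps are equally likely to be proper. Fix one of them, $\sigma$. Then $\expec X^2/(\expec X)^2$ is the average of $e^{Q}$ over balanced maps $\sigma'$, where $Q$ is the sum of $W(u,v)$ over pairs that are monochromatic in both $\sigma$ and $\sigma'$. By Stirling's formula, a uniformly random map $Y\to[r]$ is balanced with probability at least $\prod_C(e\sqrt{m_C})^{-r}$. Under a uniformly random map $\sigma'$, the $r$ classes of $\sigma$ contribute independently to $Q$. Thus
\begin{equation}\label{eq:second}
\frac{\expec X^2}{(\expec X)^2}\le\Big(\expec e^{Q_I}\prod_{C\in\mathcal C}e\sqrt{m_C}\Big)^r,
\end{equation}
where $Q_I$ is the contribution of one class $I$ of $\sigma$. Note that $|I|=|m|$.

For non-empty $B\subseteq I$, let $Q(B)$ be the sum of $W$ over pairs of distinct vertices of $B$. We claim that
\[
Q(B)\le(1-\eps/2)\lambda(|B|-1).
\]
For $|B|\ge2/\eps$, this follows from $Q(B)\le w(m)|B|/2\le(1-\eps)\lambda|B|$. For smaller $B$, it follows from $\omega=o(\lambda)$. Since $\ln r\ge(1-7\delta)\lambda$, we obtain
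\[
e^{Q(B)}r^{-(|B|-1)}\le D^{-\eps(|B|-1)/4}.
\]

Call $B$ \emph{large} if $|B|\ge\max\{2,|m|D^{-\eps/8}\}$. Now $Q_I$ is the sum of $Q(B)$ over the colour classes $B$ of $\sigma'$ restricted to $I$. The classes that are not large contribute at most $\omega|m|^2D^{-\eps/8}$ in total. Any given disjoint sets $B$ are all monochromatic under $\sigma'$ with probability $\prod_B r^{-(|B|-1)}$. Summing over families of disjoint large sets gives
\[
\ln\expec e^{Q_I}\le\omega|m|^2D^{-\eps/8}+\sum_{B\text{ large}}D^{-\eps(|B|-1)/4}.
\]
There are at most $|m|(e|m|/j)^{j-1}\le|m|(eD^{\eps/8})^{j-1}$ large sets of size $j$. So \eqref{eq:msize} gives $\ln\expec e^{Q_I}\le\pl aD^{-\eps/8}=o(a/h)$. Also,
\[
\sum_C\ln(e\sqrt{m_C})=O(h(\ln a+\ln\lambda))=o(a/h),
\]
since $a\ge\lambda^{1/3}$ and $h=O(\ln\lambda)$. By \eqref{eq:second},
\begin{equation}\label{eq:positive}
\prob(X>0)\ge\frac{(\expec X)^2}{\expec X^2}\ge\exp(-o(ra/h)).
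\end{equation}

Give each vertex of $Y\cap C$ the cost $1/m_C$. Let $f$ be the least cost of a set $F$ such that some balanced map is proper on $\Gamma[Y\setminus F]$. Changing the edges at one vertex changes $f$ by at most the cost of that vertex, and the squared costs sum to at most $rh/a$. Expose $\Gamma[Y]$ one vertex at a time. By McDiarmid's inequality, a deviation of $\eps r/2$ from $\expec f$ in a given direction has probability at most $\exp(-\eps^2ra/(2h))$.

Since $f=0$ when $X>0$, \eqref{eq:positive} forces $\expec f<\eps r/2$. Hence $f<\eps r$, except with the stated probability. In that case some colour class meets $F$ in a set of cost less than $\eps$. The rest of that class realises $m$.
\end{proof}

The bound in Lemma~\ref{lem:second} is too weak for a union bound over all sets $Y$. We amplify it using Finner's inequality \cite{Fin}, in the following form. Suppose that each of the events $E_1,\dots,E_N$ is determined by a subset of a family of independent variables, and that each variable belongs to at most $\ell$ of these subsets, where $\ell\ge1$. Then
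\begin{equation}\label{eq:finner}
\prob\Big(\bigcap_iE_i\Big)\le\prod_i\prob(E_i)^{1/\ell}.
\end{equation}

\begin{lemma}\label{lem:every}
A.a.s.\ the following holds for every $t\ge0$ and every admissible $m=(m_C)_{C\in\mathcal C}$ in $V_t$. If $A\subseteq V_t$ satisfies $|A\cap C|\ge D^{1-\delta}a_t$ for all $C\in\mathcal C$, then some subset of $A$ realises $m$ in $G$.
\end{lemma}
\begin{proof}
Fix $t$, $m$ and $A$. Let $r=\lfloor D^{1-6\delta}\rfloor$ and $g=\lfloor D^{4\delta}\rfloor$. By \eqref{eq:msize}, $grm_C\le D^{1-\delta}a$. So we can choose $rm_C$ disjoint sets of size $g$ in each $A\cap C$. Call these sets \emph{columns}, and let $A'$ be their union. By \eqref{eq:window}, $\|A'\|\le\pl D^{1-2\delta}=o(T)$. Hence $d(A')=o(M)$ by \eqref{eq:thin}, and we may couple so that $G[A']\subseteq\Gamma[A']$.

A \emph{transversal} is a set consisting of one vertex from each column. For a transversal $Y$, let $E_Y$ be the event that no subset of $Y$ realises $m$ in $\Gamma$. This event depends only on the pairs inside $Y$. Each pair of vertices lies in at most a fraction $g^{-2}$ of the transversals. By \eqref{eq:finner} and Lemma~\ref{lem:second}, all the events $E_Y$ occur with probability at most
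\[
\exp\big(-g^2\eps^2ra/(2h)\big)\le\exp(-D^{1+\delta}a).
\]
If one of them fails, then a subset of $A$ realises $m$ in $G$.

We have $m_C\le|C|$ whenever a suitable $A$ exists, so there are at most $4^{|V_t|}\le\exp(\pl Da)$ choices of $A$ and $m$. The lemma therefore fails in $V_t$ with probability at most $\exp(-Da_t)$. Since $a_t$ grows geometrically for $t\ge1$, the sum of these bounds is $o(1)$.
\end{proof}

\section{Colouring $G[S]$}\label{sec:colour}

In this section $G$ is any graph satisfying the conclusions of Lemmas~\ref{lem:far}, \ref{lem:upper} and~\ref{lem:every}, and that of Lemma~\ref{lem:sparse} for $\alpha\in\{0.7,\ 1-3\delta/4,\ 1-\delta/2\}$. All further randomness is auxiliary.

\subsection{Colouring one window}

The next proof follows Kahn's idea of spending each common colour on a large independent set.

\begin{lemma}\label{lem:onewindow}
Let $t\ge0$ and $R\subseteq V_t$. Let $k$ be an integer with $T\le k\le D$ and $\Phi(R)\le2(1-6\eps)\lambda k$. Given lists of size $k$ on $R$, there is a set $Y\subseteq R$ with $\|Y\|\le D^{1-\delta/2}$ such that $G[R\setminus Y]$ can be coloured from the lists.
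\end{lemma}
\begin{proof}
Write the profile of $R$ as $\sum_iy^i$, where each $y^i$ is non-zero and $\sum_iw(y^i)\le\Lambda:=2(1-5\eps)\lambda k$. Let $y$ equal $2(1-2\eps)\lambda y^i/w(y^i)$ with probability $w(y^i)/\Lambda$, and let $y=0$ with the remaining probability. Put $m_C=\lceil y_C\rceil+a$ for each cell $C$ of $V_t$.

Any $z$ with $0\le z\le m$ is a sum $z'+z''$ of non-negative vectors with $z'\le y$ and $|z''|\le h(a+1)$. It follows that
\[
w(m)\le w(y)+2\omega h(a+1)\le2(1-\eps)\lambda.
\]
So $m$ is admissible, as is its restriction to any non-empty set of cells. Moreover,
\begin{equation}\label{eq:mean}
(1-\eps)\,\expec m_C\ge\frac{(1-\eps)(1-2\eps)}{(1-5\eps)k}|R\cap C|\ge\frac{1+2\eps}k|R\cap C|.
\end{equation}

Put $P=D^{1-\delta}a$. Call a colour \emph{common} in a cell $C$ if it is in the lists of at least $P$ uncoloured vertices of $R\cap C$. While some unused colour $c$ is common in some cell, perform the following step. Call the cells in which $c$ is common \emph{active}, and draw a fresh copy of $m$. By Lemma~\ref{lem:every}, the uncoloured vertices with $c$ in their lists contain a set realising the restriction of $m$ to the active cells. Give this set the colour $c$.

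Fix a cell $C$. The values of $m_C$ drawn in the steps where $C$ is active are independent and identically distributed, and lie between $a$ and $\pl a$. By \eqref{eq:mean} and Chebyshev's inequality, $\lceil(1-\eps)k\rceil$ such values have sum greater than $|R\cap C|/(1-\eps)$ with probability $1-\pl/k$. When this happens, $C$ cannot be active that many times. Hence we may fix an outcome in which each cell is active in at most $(1-\eps)k$ steps. There are then at most $hk$ steps in all.

Consider the pairs $(v,c)$ such that $v$ is still uncoloured, $c$ is a used colour in its list, and the cell of $v$ was inactive when $c$ was used. There are at most $h^2kP$ such pairs. So all but at most $2h^2P/\eps$ uncoloured vertices have at least $k_1=\lceil\eps k/2\rceil$ unused colours in their lists. Keep $k_1$ unused colours for each of these vertices, and let $Y_c$ be the set of vertices keeping $c$.

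No unused colour is common, so $|Y_c|\le hP$. By \eqref{eq:window}, $\|Y_c\|\le D^{1-3\delta/4}$. Let each of these vertices choose one of its $k_1$ colours uniformly and independently. By Lemma~\ref{lem:sparse}, the expected number of monochromatic edges is
\[
\sum_c\frac{e(Y_c)}{k_1^2}\le\frac{400D^{1-3\delta/4}|R|}{k_1}\le\pl D^{1-3\delta/4}a.
\]
Take an outcome with at most this many, and uncolour one end of each. The set $Y$ of uncoloured vertices now has size at most $\pl D^{1-3\delta/4}a$. By \eqref{eq:window}, $\|Y\|\le D^{1-\delta/2}$.
\end{proof}

\subsection{Sharing colours between windows}

Vertices in neighbouring zones may have many edges between them, so we give nearby windows disjoint sets of colours. The number of zones is not bounded in terms of $D$, and for this reason we choose these sets by a rule with finite range of dependence.

\begin{lemma}\label{lem:palette}
Let $S\subseteq V$, and let each $v\in S$ have a list $L(v)$ of $k\ge\eps D/(2\lambda)$ colours. There exist a set $X\subseteq S$ and sets of colours $P_t$, $t\in\mathbb Z$, each partitioned into $P_t'$ and $P_t''$, such that
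\begin{enumerate}
\item $P_t\cap P_{t'}=\emptyset$ whenever $0<|t-t'|\le q$;
\item $|X\cap Z_s|\le\beta^{2s}$ for all $s$;
\item if $v\in(S\cap V_t)\setminus X$, then $|L(v)\cap P_t'|\ge(1-4\eps)k/q$ and $|L(v)\cap P_t''|\ge\eps k/(2q)$.
\end{enumerate}
\end{lemma}
\begin{proof}
For each colour $c$ independently, mark each integer independently with probability $\rho$. Put $c$ in $P_t$ if, for some $0\le j<\ell$, the integer $t-j(q+1)$ is the last marked integer that is at most $t+q$. If $c\in P_t\cap P_{t'}$ with $t<t'\le t+q$, then both memberships use the same mark, so $q+1$ divides $t'-t$. This is impossible, which proves (a).

We have
\[
\prob(c\in P_t)=\sum_{j=0}^{\ell-1}\rho(1-\rho)^{j(q+1)+q}.
\]
This tends to $1/(q+1)$ as $\ell\to\infty$ and then $\rho\to0$. Fix constants $\rho$ and $\ell$ for which it is at least $1/(q+2)\ge(1-2\eps)/q$. Put each colour of $P_t$ in $P_t''$ independently with probability $\eps$, and otherwise in $P_t'$.

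Let $X$ be the set of vertices for which an inequality in (c) fails. By Chernoff's bound, a given vertex lies in $X$ with probability $\exp(-\Omega(D/\lambda))$. Since $|Z_s|\le\|V\|\beta^{2s}$, Markov's inequality shows that (b) fails for a given $s$ with probability $o(1)$, uniformly in $s$. This event depends only on random choices at integers within a bounded distance of $s$. It is therefore mutually independent of all but $O(1)$ of the other such events. By the Lov\'asz local lemma, with positive probability none of them occurs.
\end{proof}

We can now prove the main theorem.

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $S\subseteq V$. If $I_1,\dots,I_j$ are the classes of a proper colouring of $G[S]$, then Lemma~\ref{lem:upper} gives
\[
\Phi(S)\le\sum_iw(I_i)\le2(1+10\eps)\lambda j.
\]
As $\Phi(S)\le2D$, this proves the lower bound. For the upper bound, we show that $G[S]$ can be coloured from any lists $L(v)$ of size
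\[
k=\Big\lceil(1+20\eps)\frac{\Phi(S)+\eps D}{2\lambda}\Big\rceil.
\]

Take $X$ and the sets $P_t$ from Lemma~\ref{lem:palette}. Each cell $C$ lies in exactly $q$ windows. Divide $S\cap C$ as equally as possible among them, and let $S_t\subseteq V_t$ be the set of all vertices assigned to $V_t$. By Proposition~\ref{prop:basic}(a),
\begin{equation}\label{eq:group}
\Phi(S_t)\le\Phi(S)/q+O(h\ln\lambda)\le(\Phi(S)+\eps D)/q.
\end{equation}
Replace the list of each $v\in S_t\setminus X$ by $L(v)\cap P_t$, and leave the lists on $X$ unchanged. All lists still have more than $3T$ colours, since $T=o(k)$.

\medskip\noindent\emph{Claim. Every $R\subseteq S_t\setminus X$ can be coloured from the new lists, even after up to $2T$ colours are removed from each list.}

\smallskip
Each list retains at least $k'=\lceil(1-5\eps)k/q\rceil$ colours from $P_t'$, and at least $T$ from $P_t''$. By \eqref{eq:group}, $\Phi(R)\le2(1-6\eps)\lambda k'$. Apply Lemma~\ref{lem:onewindow} with the colours from $P_t'$, noting that $V_t\subseteq V_0$ if $t<0$. This colours all of $R$ except a set $Y$ with $\|Y\|\le D^{1-\delta/2}$. By Lemma~\ref{lem:sparse}, every non-empty subgraph of $G[Y]$ has a vertex of degree at most $800D^{1-\delta/2}<T$. So $Y$ can be coloured greedily from $P_t''$. This proves the claim.

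\medskip
Suppose that $G[S]$ cannot be coloured from the new lists, and let $H\subseteq S$ be a minimal set that cannot be coloured. Then $G[H]$ has minimum degree at least $2T$. By Lemma~\ref{lem:sparse},
\begin{equation}\label{eq:use}
e(Y)\le D^{3/4}|Y|\quad\text{whenever }\|Y\|\le D^{0.7}.
\end{equation}
Hence $\|H\|>D^{0.7}$. By \eqref{eq:zones}, some $s$ satisfies $|H\cap Z_s|>D^{2/3}\beta^{2s}$. Take the largest such $s$, and define
\[
N=\beta^{2s},\qquad H_1=H\setminus U_s,\qquad H_2=H\setminus U_{s+1}.
\]
We shall find a non-empty part of $H$ that can be coloured last.

First we show that $H_2$ is small. By the choice of $s$, we have $\|H_1\|\le2\beta^2D^{2/3}$ and $|H_1\setminus H_2|\le D^{2/3}\beta^2N$. Every vertex of $H_2\setminus B_s$ has at least $T$ neighbours in $H_1$. Lemma~\ref{lem:far} and \eqref{eq:use} give
\[
T(|H_2|-N)\le2e(H_1)\le2D^{3/4}\big(|H_2|+D^{2/3}\beta^2N\big).
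\]
Since $T\ge D/\lambda^2$ and $3/4+2/3-1<1/2$, it follows that $|H_2|\le D^{1/2}N$.

Next, as $|X\cap Z_s|\le N$, there is a $t$ with $s-q<t\le s$ such that $R=(H\cap S_t)\setminus X$ has at least $(D^{2/3}-1)N/q$ vertices. Define
\[
Y_0=H_2\cup B_{t-2}\cup(X\cap U_{s+1}).
\]
Then $|Y_0|\le2D^{1/2}N$ and $\|Y_0\|\le3\beta^2D^{2/3}$. Starting from $Y_0$, repeatedly add a vertex of $R$ that has at least $T$ neighbours in the current set. Stop when there is no such vertex, or when $j=\lceil D^{1/2}N\rceil$ vertices have been added. Let $Y$ be the final set.

The added vertices have weight at most $\beta^{q-s}$, so
\[
\|Y\|\le\|Y_0\|+j\beta^{2q-2s}\le D^{0.7}.
\]
If $j$ vertices were added, then \eqref{eq:use} would give $jT\le e(Y)\le3jD^{3/4}$, which is false. Thus every vertex of $R'=R\setminus Y$ has fewer than $T$ neighbours in $Y$. Also $R'$ is non-empty, because $|Y|\le3j<|R|$.

By the minimality of $H$, we can colour $H\setminus R'$. Suppose that a vertex $u\in H\setminus R'$ receives a colour from $P_t$. If $u\in X\cup R$, then $u\in Y$. Otherwise, Lemma~\ref{lem:palette}(a) shows that $u\in S_{t'}$ for some $t'$ with $|t'-t|>q$. If $t'>t+q$, then $t'\ge s+2$, so $u\in H_2\subseteq Y$. If $t'<t-q$, then $u\in U_{t-2}$. In all cases $u\in Y\cup U_{t-2}$.

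Each vertex of $R'$ lies in $V_t\setminus B_{t-2}$, so it has fewer than $T$ neighbours in $U_{t-2}$. Its coloured neighbours therefore use fewer than $2T$ colours from its list. By the claim, the colouring extends to $H$. This contradiction completes the proof.
\end{proof}

\section{Site percolation and other applications}\label{sec:appl}

In this section we return to the original $W$ of Definition~\ref{def:phi}, and write $x_v=d(v)/\sqrt M$. Theorem~\ref{thm:main} applies along every sequence of pairs $(\bd,V)$ that satisfies its hypotheses. It therefore also applies, by conditioning, to a random pair that satisfies them a.a.s.

\begin{proof}[Proof of Corollary~\ref{cor:perc}]
Let $S$ be the set of surviving vertices. By Corollary~\ref{cor:explicit} with $V=S$, it suffices to show that a.a.s.\ $\Phi_0(S)\sim pD$.

Put $s_j=|S\cap[j]|$, and note that $x_1=o(1)$ and $D\le x_1^2n$. Apply Chernoff's bound along a geometric sequence of indices whose ratio tends to $1$ slowly. Since $pD\to\infty$, this shows that a.a.s.\ $s_j\sim pj$ uniformly for $D\le j\le n$. Summation by parts then gives
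\[
x(S\cap[j])=(1+o(1))p\,x([j])+O(x_1pD).
\]
Hence, uniformly for $j\ge D$,
\[
\frac{x(S\cap[j])}{\sqrt{s_j}}=\sqrt p\,\frac{x([j])}{\sqrt j}+o(\sqrt{pD}).
\]
For $j<D$, we have $x(S\cap[j])^2\le x_1^2s_j^2=o(pDs_j)$ and $x([j])^2=o(Dj)$. Taking the maximum over $j$ completes the proof.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:gnp}]
For the $d$-regular sequence, $\Delta^2=o(M)$ and $\Phi_0(S)=|S|d/n$, so Corollary~\ref{cor:explicit} applies directly.

Conditional on its degrees, $\mathcal G(n,d/n)$ is uniformly distributed. A.a.s.\ it has $M\sim nd$ and $\Delta=O(d+\ln n)$, so $\Delta^2=o(M)$. By Markov's inequality, a.a.s.\ $\sum_v(d(v)-d)^2=o(nd^2)$. The Cauchy--Schwarz inequality now gives
\[
\frac{d(U)}{\sqrt{|U|M}}=\sqrt{|U|d/n}+o(\sqrt d)
\]
uniformly over non-empty $U$. Thus $\Phi_0(S)=|S|d/n+o(d)$ uniformly in $S$, and Corollary~\ref{cor:explicit} applies again.
\end{proof}

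\begin{proof}[Proof of Corollary~\ref{cor:power}]
We have $\Delta=O(n^{1/(\tau-1)})=o(n)$. Since $\tau>2$, any $o(n)$ vertices have total degree $o(n)$, so $J=o(M)$.

Put $\nu=n^{(3-\tau)/2}$. The number of vertices with $x_v\ge z$ is $O(\nu z^{1-\tau})$ uniformly in $z>0$. For fixed $z$, it is asymptotic to $c\mu^{(1-\tau)/2}\nu z^{1-\tau}$. Let $V=\{v:x_v\le\ln n\}$, which omits $o(\nu/\ln n)$ vertices. We show that $\Phi(V)/\nu$ converges.

Fix a large constant $B$. The set $Y=\{v:x_v<1/B\}$ has $\|Y\|=O(\nu B^{\tau-3})$, so
\[
\Phi(Y)\le\Phi_0(Y)\le4\|Y\|=O(\nu B^{\tau-3}).
\]
By subadditivity, the set of vertices with $x_v>B$ has $\Phi$ at most
\[
\sum_{v:\,x_v>B}W(v,v)=O(\nu B^{1-\tau}\ln B).
\]
Round the remaining weights up to powers of $1+1/B$, which changes their $\Phi$ by a factor $1+O(1/B)$. Their profile has boundedly many coordinates, and after division by $\nu$ it converges to a limit depending only on $\tau,c,\mu$ and $B$. On such profiles, $\Phi$ is homogeneous, and it is continuous by subadditivity and monotonicity.

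Letting $B\to\infty$, we conclude that $\Phi(V)/\nu$ tends to a finite limit $\kappa_0=\kappa_0(\tau,c,\mu)$. Proposition~\ref{prop:basic}(b), applied to the vertices with $1\le x_v\le2$, shows that $\kappa_0>0$. Thus $D=\Phi(V)$ satisfies $2\ln D\sim(3-\tau)\ln n$, and \eqref{eq:cap} holds with $K=2$. Theorem~\ref{thm:main} gives the result with $\kappa=\kappa_0/(3-\tau)$, since the omitted vertices change $\chi$ and $\ch$ by $o(\nu/\ln n)$.
\end{proof}

\end{document}
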